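\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\nd}{\nabla}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\cs}{\operatorname{cs}}
\newcommand{\ip}[1]{\langle #1\rangle}

\begin{document}

\title[Minimisers and a Willmore limit]{Minimisers and a Willmore limit for the conformally invariant Yang-Mills energy on 6-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the variational problem for the conformally invariant action $\cS$ that Gover, Peterson, and Sleigh defined on gauge connections over a closed Riemannian 6-manifold. Bounded action allows curvature to concentrate along surfaces. We show that the exact cost of concentrating along a surface is $16\pi^2$ times its Willmore energy.

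On the round 6-sphere, we prove that $64\pi^3$ is the sharp threshold below which arbitrary sequences of connections are compact away from finitely many points. For $N\geq4$, the infimum of $\cS$ on every $SU(N)$-bundle lies strictly below this threshold, however large the Chern number. We deduce that on each such bundle the infimum is realised by a finite tree of solutions of the conformal Yang-Mills equations, each smooth outside a finite set.
\end{abstract}

\thanks{2020 \textit{Mathematics Subject Classification}. primary: 53C07, 58E15; secondary: 53C18, 49Q20.}

\maketitle

\section{Introduction}

Much of the variational theory of the Yang-Mills energy on 4-manifolds rests on three facts. The energy is at least $8\pi^2|c_2|$. A sequence of connections of bounded energy can concentrate at only finitely many points \cite{U2,Sed}. On the 4-sphere, the infimum is attained on every $SU(N)$-bundle \cite{ADHM}. All three are bound up with conformal invariance.

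In \cite{GPS}, Gover, Peterson, and Sleigh found a conformally invariant action in dimension 6. For a connection $A$ with curvature $F_A$ on a closed manifold $(M,g)$ it is
\begin{equation}\label{action}
\cS(A)=\int_M\ip{F_A,Q_2^AF_A}\,dv,\qquad Q^A_2=d_A\delta_A-4P\#+2J,
\end{equation}
where $P$ is the Schouten tensor and $J$ is its trace. Its Euler-Lagrange equations $\mathfrak{D}A=0$ are the \emph{conformal Yang-Mills equations}. These authors asked whether the 4-dimensional theory belongs to a larger picture, and proposed carrying its study to higher dimensions. The equations have since been constructed in all even dimensions \cite{GLWZ,BGKW}, and symmetric solutions and their Hessians have been studied \cite{Jiang}. As far as we know, it has remained open what becomes of the three facts above.

Here we take up this question in dimension 6. The difficulty is that $\cS$, which on flat space is $\int|\delta_AF_A|^2$, does not control the scale-invariant integral $\int|F_A|^3$. The answer turns out to be governed by another conformal invariant. This is the Willmore energy of a closed surface $\Sigma\subset M$, in the form
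\begin{equation}\label{willmore}
\cW(\Sigma)=\int_\Sigma\Big(\frac14|H|^2+\tr_\Sigma P\Big)\,d\cH^2
\end{equation}
found by Graham and Witten \cite{GW}. Here $H$ is the trace of the second fundamental form, and $\cH^2$ is Hausdorff measure. A round 2-sphere in $S^6$ has $\cW=4\pi$.

Consider any sequence of connections with bounded action and bounded Yang-Mills energy. No equation is assumed. We show that its curvature concentrates on a rectifiable surface, with density at least $8\pi^2$, and that the action lost in the limit bounds a Willmore integral over that surface. See Theorems \ref{structure} and \ref{lower}. For structure group $SU(N)$ with $N\geq3$, every closed oriented embedded surface $\Sigma$ occurs, and the bound is attained. Informally,
\begin{equation}\label{key}
\cS(A\text{ with an instanton sheet along }\Sigma)=\cS(A)+16\pi^2\,\cW(\Sigma).
\end{equation}
Moreover, twisting the sheet changes the third Chern class at no cost. See Theorem \ref{recovery} and Corollary \ref{relax}.

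Our main results concern the round sphere. Let $E_k$ be the infimum of $\cS$ on the $SU(N)$-bundle over $S^6$ with $\int\ch_3=k$. For $N\geq4$ there is a constant $c>0$ with
\begin{equation}\label{bounds}
c\leq E_k<64\pi^3\qquad\text{for all }k\neq0.
\end{equation}
Thus there is no topological lower bound that grows with the charge. The constant $64\pi^3=16\pi^2\cdot4\pi$ is also the exact threshold for compactness: below it, any sequence of connections subconverges away from a finite set, and at it this fails. See Theorems \ref{threshold} and \ref{infimum}. So the direct method applies to every one of these bundles. In Theorem \ref{exist} we prove that a minimising sequence splits into finitely many smooth solutions $A^1,\dots,A^m$ of $\mathfrak{D}A=0$ on finitely punctured spheres, with no loss of action:
\[
E_k=\cS(A^1)+\dots+\cS(A^m).
\]
Here each action is computed in a metric with cylindrical ends. We do not prove that the punctures are removable; see Section \ref{comment}. On other manifolds the infimum need not be attained. Corollary \ref{KE} computes it exactly for infinite families of bundles over K\"ahler-Einstein 3-folds, and shows that it is attained on only finitely many members of each family.

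Several earlier works are close to ours in method. For exact Yang-Mills connections, concentration in codimension 4 was analysed by Tian \cite{Tian}, following Lin \cite{Lin}, and by Naber and Valtorta \cite{NV}. Section \ref{seq} adapts the scheme of Lin and Tian. Formula \eqref{key} is a gauge-theoretic relative of De Giorgi's approximation of the Willmore functional \cite{BP,RS}, and Moser \cite{Moser} proved an analogue of Theorem \ref{lower} for maps with square-integrable tension field. Instantons were glued along minimal submanifolds by Brendle \cite{Brendle}. Our threshold plays the role that the Li-Yau inequality \cite{LY} plays in Simon's work on Willmore minimisers \cite{Simon}. The test connections for the strict inequality in \eqref{bounds} come from a symmetry reduction of the kind Gastel \cite{Gastel} used to find Yang-Mills connections on every $SO(6)$-bundle over $S^6$. Finally, Gastel and Scheven \cite{GS} have minimised higher-order gauge functionals that contain the term $\int|F_A|^3$ in dimension 6. That term excludes the phenomena found here.

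\section{Notation and background}

All metrics are Riemannian, and $M$ is a closed, connected, oriented 6-manifold. Unless we say otherwise, connections are smooth $SU(N)$-connections on Hermitian bundles of rank $N$, and constants may depend on $N$. We use the norm $|\xi|^2=-\tr\xi^2$ on the Lie algebra, so our action differs in sign from that of \cite{GPS}. We put $|F|^2=\frac12\ip{F_{ab},F^{ab}}$. An instanton of charge one on $\R^4$ then has energy $8\pi^2$. We write $\star$ for the Hodge star, $\Delta$ for the Hodge Laplacian, and $a*b$ for any bilinear expression with smooth bounded coefficients. We pass to subsequences without further comment.

\subsection{The stress tensor}

The \emph{current} and the \emph{stress tensor} of a connection are
\[
j=\delta_AF,\qquad T_{ab}=|F|^2g_{ab}-2\ip{F_{ac},F_b{}^c}.
\]
Thus $\tr T=2|F|^2$ and $T(X,X)=|F|^2|X|^2-2|\iota_XF|^2$. The Bianchi identity gives $\nd^aT_{ab}=2\ip{j^c,F_{bc}}$. Hence, for compactly supported Lipschitz vector fields $X$,
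\begin{equation}\label{div}
\int\big(\ip{T,\nd X}+2\ip{j,\iota_XF}\big)\,dv=0.
\end{equation}
One integration by parts in \eqref{action} shows that
\[
\cS(A)=\int_M\cL\,dv,\qquad \cL:=|j|^2+2P^{ab}T_{ab}.
\]
We use this as the definition of $\cS$ for less regular connections. It is continuous on $W^{2,2}$, since $W^{2,2}\subset W^{1,3}\subset L^6$.

If $\hat g=e^{2\Upsilon}g$, then $\hat\jmath=e^{-2\Upsilon}(j-2\iota_{\nd\Upsilon}F)$, while $T^{ab}dv$ is unchanged. The transformation rule for $P$ then gives
\begin{equation}\label{conf}
\hat\cL\,d\hat v=\big(\cL-2\nd^a(T_{ab}\nd^b\Upsilon)\big)\,dv.
\end{equation}
On $\R^6$, on the unit sphere $S^6$, and on the cylinder $\R_t\times S^5$, we have respectively
\begin{equation}\label{three}
\cL=|j|^2,\qquad \cL=|j|^2+2|F|^2,\qquad \cL=|j|^2+4|\iota_{\partial_t}F|^2.
\end{equation}

\subsection{Results from the literature}

We will make repeated use of the following.

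\smallskip
\noindent\textbf{(A)} (Fefferman-Phong \cite{Fef}.) For $V\geq0$ on $\R^6$ and compactly supported Lipschitz $u$,
\[
\int Vu^2\leq C\Big(\sup_{x,\rho}\rho^{-2}\int_{B_\rho(x)}V^2\Big)^{1/2}\int|du|^2.
\]

\noindent\textbf{(B)} (Uhlenbeck \cite{U2}; see also \cite{Weh}.) On a nearly Euclidean unit 6-ball, a connection with $\|F\|_{L^3}$ small has a Coulomb gauge, in which $\delta A=0$ and $\|A\|_{W^{1,3}}\leq C\|F\|_{L^3}$. A weak Yang-Mills connection of class $W^{1,3}$ is smooth in such a gauge. Yang-Mills connections on $S^5$ with $\|F\|_{L^3}\leq K$ form a $C^\infty$-compact set modulo gauge.

\smallskip
\noindent\textbf{(C)} A Yang-Mills connection of finite energy on $\R^4$ extends to $S^4$ \cite{U1}. For a Yang-Mills connection on $S^4$, each of $\int|F^+|^2$ and $\int|F^-|^2$ is either zero or at least $8\pi^2$. This is the gap theorem of Gursky, Kelleher, and Streets \cite[Theorem 1.1]{GKS}, whose squared norm is twice ours.

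\section{Sequences of bounded action}\label{seq}

\subsection{Two local estimates}

All balls in this section are geodesic balls, small enough that after scaling to unit radius the metric is $C^3$-close to the Euclidean one. We write
\[
\theta(x,\rho)=\rho^{-2}\int_{B_\rho(x)}|F|^2.
\]
Both $\theta$ and $\int|j|^2$ are scale invariant. The first estimate extends Price's monotonicity formula \cite{Price}.

\begin{lem}\label{mono}
Fix $x$, let $r$ be the distance from $x$, and let $0<\sigma<\rho$. Put $D=\int_{B_\rho\setminus B_\sigma}r^{-2}|\iota_{\partial_r}F|^2$. Then
\[
|\theta(x,\rho)-\theta(x,\sigma)-2D|\leq\|j\|_{L^2(B_\rho)}\big(\theta(x,\sigma)+D\big)^{1/2}+C\rho^2\theta(x,\rho).
\]
In particular, $\theta(x,\sigma)+D\leq C\big(\theta(x,\rho)+\|j\|^2_{L^2(B_\rho)}\big)$.
\end{lem}

\begin{proof}
Apply \eqref{div} to $X=(\max(r,\sigma)^{-2}-\rho^{-2})_+\,r\partial_r$. Since $\nd(r\partial_r)=g+O(r^2)$,
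\[
\int\ip{T,\nd X}=2\theta(x,\sigma)-2\theta(x,\rho)+4D+O\big(\rho^2\theta(x,\rho)\big).
\]
Also $\int|\iota_XF|^2\leq\theta(x,\sigma)+D$. Now use the Cauchy-Schwarz inequality.
\end{proof}

Call a ball \emph{$\eps$-small} if $\theta\leq\eps$ for every ball contained in it.

\begin{lem}\label{epsreg}
If $\eps$ is small enough and $B_\rho(x)$ is $\eps$-small, then
\[
\int_{B_{\rho/2}(x)}|F|^3\leq C\eps^{1/2}\big(\theta(x,\rho)+\|j\|_{L^2(B_\rho)}^2\big).
\]
\end{lem}

\begin{proof}
Scale so that $\rho=1$. Let $\chi$ be a cutoff supported in $B_{3/4}$ and equal to 1 on $B_{1/2}$. Apply (A) to the restriction of $|F|$ to $B_{3/4}$. With Kato's inequality, this gives
\[
\int|F||\chi F|^2\leq C\eps^{1/2}\int|\nd(\chi F)|^2.
\]
Since $d_AF=0$, the Weitzenb\"ock formula gives
\[
\int|\nd(\chi F)|^2\leq C\int_{B_1}(|F|^2+|j|^2)+C\int|F||\chi F|^2.
\]
For small $\eps$ the last term is absorbed, and the lemma follows.
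\end{proof}

\subsection{The concentration set}

A \emph{bounded sequence} on a 6-manifold $U$ consists of metrics $g_i$ and connections $A_i$, defined on open sets that exhaust $U$, such that $g_i\to g$ in $C^\infty_{loc}$ and the measures $|F_i|^2dv$ and $|j_i|^2dv$ are locally uniformly bounded. The bundles may vary with $i$. Let $\mu$ and $\kappa$, respectively, be the weak limits of these measures.

Fix a small constant $\eps_0>0$. A point is \emph{regular} if some ball about it satisfies
\[
\rho^{-2}\mu(B_\rho)+\kappa(B_\rho)<\eps_0.
\]
The remaining points form a closed set $\Sigma$, the \emph{concentration set}. By Lemmas \ref{mono} and \ref{epsreg} and by (B), near a regular point there are Coulomb gauges in which the $A_i$ are small in $W^{1,3}$. In such a gauge,
\begin{equation}\label{coulomb}
\Delta A=j+A*\partial A+A*A*A,
\end{equation}
so the $A_i$ are bounded in $W^{2,2}_{loc}$. The transition functions are then bounded in $W^{3,2}_{loc}$. We obtain a weak limit $A$, which is a $W^{2,2}_{loc}$ connection on $U\setminus\Sigma$. There $F_i\to F_A$ strongly and $j_i\to j_A$ weakly in $L^2_{loc}$.

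By Lemma \ref{mono}, $\theta$ is locally bounded, uniformly in $i$ and in the radius. So rescaling a bounded sequence about points of a compact set, by radii tending to zero, produces a bounded sequence on $\R^6$. A \emph{blow-up at $x$} is such a rescaling about the fixed point $x$, where the index $i$ grows so fast that the new limit measures are limits of rescalings of the old ones. Near $x$, both $\kappa$ and the limit of $r^{-2}|\iota_{\partial_r}F_i|^2dv$ are finite measures, so their masses on shrinking punctured balls tend to zero. Hence in a blow-up we may assume that
\begin{equation}\label{conical}
j_i\to0\quad\text{and}\quad\iota_{\partial_r}F_i\to0\qquad\text{in }L^2_{loc}(\R^6\setminus\{0\}).
\end{equation}

We also note a consequence of \eqref{div}. Suppose that on some open set $\kappa=0$ and $\iota_XF_i\to0$ in $L^2_{loc}$, where $\nd_{(a}X_{b)}=cg_{ab}$ with $c$ constant. Testing with $\varphi X$ gives
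\begin{equation}\label{invariant}
\int(X\varphi+2c\varphi)\,d\mu=0.
\end{equation}
So $\mu$ is invariant if $X$ is a translation, and homogeneous of degree 2 if $X$ is the Euler field.

\begin{thm}\label{structure}
For any bounded sequence, $\Sigma$ is 2-rectifiable and has locally finite $\cH^2$-measure. There is a function $\Theta\geq8\pi^2$ on $\Sigma$ such that, with $\nu=\Theta\,\cH^2|_\Sigma$,
\[
\mu=|F_A|^2dv+\nu,\qquad T_i\,dv\rightharpoonup T_A\,dv+\Pi\,\nu.
\]
Here $\Pi$ is the orthogonal projection onto the approximate tangent plane of $\Sigma$.
\end{thm}

In this situation we say that $A_i$ \emph{converges to} $(A,\Sigma,\Theta)$.

\begin{proof}
By Lemma \ref{mono}, $\mu(B_\rho)\leq C\rho^2$ locally, and the limit $\Theta(x)=\lim_{\rho\to0}\mu(B_\rho(x))/\pi\rho^2$ exists unless $x$ is one of the countably many atoms of $\kappa$. On $\Sigma$ it is at least $\eps_0/\pi$. So $\nu:=\mu|_\Sigma$ is locally comparable to $\cH^2|_\Sigma$, and $\mu=|F_A|^2dv+\nu$. The first summand has 2-density zero at $\cH^2$-almost every point. Thus $\nu$ has positive finite 2-density $\nu$-almost everywhere. By Preiss's theorem \cite{Preiss}, $\Sigma$ is rectifiable and $\nu=\Theta\,\cH^2|_\Sigma$.

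The limit of $T_i\,dv$ has the form $T_A\,dv+\tau\nu$, where $\tau\leq g$ and $\tr\tau=2$. Blow up at a $\nu$-typical point $x$, with tangent plane $L$. The new sequence has $\kappa=0$ and $\mu=\Theta(x)\cH^2|_L$, and its limiting stress is $\tau(x)\mu$. This is divergence-free by \eqref{div}, so $\tau(x)$ annihilates $L^\perp$. It follows that $\tau(x)=\Pi$.

It remains to prove that $\Theta(x)\geq8\pi^2$. We continue with the blow-up, in coordinates $(z,y)\in L\times L^\perp$. Since $\tau(x)=\Pi$, the forms $b_i=(\iota_{\partial/\partial z^1}F_i,\iota_{\partial/\partial z^2}F_i)$ tend to zero in $L^2_{loc}$. The mean of $e_i(z)=\int_{|y|<1}|F_i|^2dy$ over the unit disc tends to $\Theta(x)$. By Chebyshev's inequality and the weak $L^1$ bound for the maximal function, there are points $z_i$ in that disc with
\begin{equation}\label{slice}
\limsup e_i(z_i)\leq\Theta(x),\qquad \sup_{\rho\leq1}\rho^{-2}\int_{|z-z_i|<\rho,\ |y|<1}|b_i|^2\to0.
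\end{equation}

For a point $p$, let $r_i(p)$ be the largest $\rho\leq1$ for which $B_\rho(p)$ is $(\eps_0/2)$-small. This function is positive and Lipschitz. By Lemma \ref{mono}, it is bounded below, uniformly in $i$, on compact sets disjoint from $L$. No point of $L$ is regular, so $r_i(z_i,0)\to0$. Hence the minimum $s_i$ of $r_i(z_i,\cdot)$ on $|y|\leq1$ tends to zero, and is attained at points $y_i\to0$.

Rescale about $(z_i,y_i)$ so that $s_i$ becomes 1, and let $\mu'$ be the new limit measure. All points with $z=0$ are regular, by the choice of $s_i$. By \eqref{slice} and \eqref{invariant}, $\mu'$ is invariant under translations in $z$. So all points are regular. The limit is then a smooth Yang-Mills connection with $b=0$, and hence is the pull-back of a Yang-Mills connection $B$ on $\R^4$. If $B$ were flat, then $\mu'=0$, and Lemma \ref{mono} would make $B_2(0)$ eventually $(\eps_0/2)$-small. This contradicts the definition of $s_i$. Finally, restriction to $z=0$ is bounded from $W^{2,2}_{loc}$ to $W^{1,2}_{loc}$, so the restricted curvatures converge weakly to $F_B$. By (C) and \eqref{slice}, $8\pi^2\leq\int|F_B|^2\leq\Theta(x)$.
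\end{proof}

\section{The Willmore energy as a limit of the action}

\subsection{The lower bound}

A sequence on $(M,g)$ is bounded exactly when $\cS(A_i)$ and $\int|F_i|^2$ are bounded above. If $g$ is Einstein with positive scalar curvature, the first bound implies the second.

\begin{thm}\label{lower}
Let a bounded sequence on $(M,g)$ converge to $(A,\Sigma,\Theta)$. There is a normal field $H\in L^2(\nu)$ such that, for all smooth vector fields $X$,
\begin{equation}\label{meancurv}
\int_\Sigma\big(\operatorname{div}_\Sigma X+\ip{H,X}\big)\,d\nu=-\int_M\big(\ip{T_A,\nd X}+2\ip{j_A,\iota_XF_A}\big)\,dv,
\end{equation}
and
\[
\liminf\cS(A_i)\geq\cS(A)+2\int_\Sigma\Big(\frac14|H|^2+\tr_\Sigma P\Big)\Theta\,d\cH^2.
\]
\end{thm}

If $A$ extends smoothly across $\Sigma$, the right-hand side of \eqref{meancurv} vanishes by \eqref{div}. Then $H$ is the mean curvature of the varifold $(\Sigma,\Theta)$. We retain that side in general, since weak limits of connections need not be stationary; compare \cite{HLW}.

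\begin{proof}
Let $\sigma$ be the weak limit of the covector-valued measures $2\ip{j_i,\iota_{(\cdot)}F_i}dv$. Off $\Sigma$ it equals $2\ip{j_A,\iota_{(\cdot)}F_A}dv$. For any continuous $X$, the limit of $|j_i+\iota_XF_i|^2dv$ is nonnegative. By Theorem \ref{structure}, its restriction to $\Sigma$ is
\[
\kappa|_\Sigma+\sigma(X)|_\Sigma+\tfrac12|X^\perp|^2\nu.
\]
Let $k$, $s$, and $n$ be the densities of $\kappa$, $\sigma$, and $\nu$ with respect to $(\kappa+\mu)|_\Sigma$. Using a countable dense set of fields $X$, we find that almost everywhere $k+\ip{s,\xi}+\frac12n|\xi^\perp|^2\geq0$ for all vectors $\xi$. Therefore $s=nH$ for some normal vector $H$, and $k\geq\frac12n|H|^2$.

Passing to the limit in \eqref{div} now gives \eqref{meancurv}. Moreover,
\[
\lim\cS(A_i)=\kappa(M)+2\int_M\ip{P,T_A}\,dv+2\int_\Sigma\tr_\Sigma P\,d\nu,
\]
and $\kappa(M)\geq\int|j_A|^2dv+\frac12\int|H|^2d\nu$.
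\end{proof}

\subsection{Instanton sheets}

\begin{thm}\label{recovery}
Let $N\geq3$, let $A$ be a connection on an $SU(N)$-bundle $V'$ over $M$, and let $\Sigma\subset M$ be a nonempty closed oriented embedded surface. Let $V$ be any $SU(N)$-bundle such that $c_2(V)-c_2(V')$ is Poincar\'e dual to $\Sigma$. Then there are connections $A_i$ on $V$ that converge to $(A,\Sigma,8\pi^2)$ and satisfy
\[
\cS(A_i)\to\cS(A)+16\pi^2\cW(\Sigma).
\]
\end{thm}

\begin{proof}
We begin with the topology. Identify a tube about $\Sigma$ with a neighbourhood of the zero section of the normal bundle, with fibre variable $y$ and $r=|y|$. Let $W^\pm$ be the rank 2 spinor bundles of a spin$^c$ structure on the normal bundle, pulled back to the tube. Since $N\geq3$, we may write $V'=W^+\oplus W'$ on the tube. Clifford multiplication by $y/r$ is a unitary map $u:W^+\to W^-$ for $r>0$. Use it to replace $W^+$ by $W^-$ near $\Sigma$.

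In K-theory, the new bundle differs from $V'$ by the Thom class, up to sign. After interchanging $W^+$ and $W^-$ if necessary, its second Chern class is therefore $c_2(V)$. Tensoring $W^\pm$ with a line bundle of total degree $d$ on $\Sigma$ changes its number $\int\ch_3$ by $\pm d$. Now $\pi_4(SU(N))=0$, so two $SU(N)$-bundles with the same $c_2$ are isomorphic outside a ball. They differ by an element of $\pi_5(SU(N))=\Z$, which is the difference of their numbers $\int\ch_3$. So for a suitable $d$ the new bundle is $V$.

Next, give $W^\pm$ Clifford connections $\nd^\pm$ compatible with the normal connection. Choose a connection on $W'$ so that the sum on $W^+\oplus W'$ is an $SU(N)$-connection, and pull all of these back from $\Sigma$. We may assume that $A$ equals this sum near $\Sigma$. Indeed, let $\psi=0$ on $(-\infty,1]$ and $\psi=1$ on $[2,\infty)$. Since $\Sigma$ has codimension 4, the cutoffs $\psi(\log r/\log\delta)$ tend to zero in $W^{2,2}$ as $\delta\to0$. Interpolating with them changes $A$ arbitrarily little in $W^{2,2}$, and a diagonal argument removes the assumption.

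Let $\alpha=u^{-1}\nd u$. This 1-form annihilates the horizontal distribution of the normal connection. For $\lambda>0$, put
\[
A_\lambda=A+f\alpha,\qquad f=\zeta(r)\frac{\lambda^2}{\lambda^2+r^2},
\]
where $\zeta$ is a fixed cutoff of small support with $\zeta=1$ near 0. On $W^-$ this connection is $\nd^-+(1-f)u\nd u^{-1}$, so $A_\lambda$ is smooth on $V$. As $\lambda\to0$, it tends smoothly to $A$ away from $\Sigma$. Near $\Sigma$ its curvature is $G+K$, where
\[
G=df\wedge\alpha-f(1-f)\alpha\wedge\alpha,\qquad K=\big((1-f)R^++fu^{-1}R^-u\big)\oplus R',
\]
and $R^\pm$ and $R'$ are the curvatures of the pulled-back connections. The form $K$ is horizontal. The form $G$ is vertical, and where $\zeta=1$ it is the curvature of the standard instanton of scale $\lambda$ on each fibre. Thus, in the fibre metric,
\[
\star_4G=\pm G,\qquad|G|^2=\frac{48\lambda^4}{(\lambda^2+r^2)^4},\qquad|\iota_\xi G|^2=\tfrac12|\xi|^2|G|^2
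\]
for vertical $\xi$. Uniformly in $\lambda$, we have
\[
|K|+r|\nd K|+r^2|G|+r^3|\nd G|\leq C.
\]
It follows that $|F|^2dv$ and $T\,dv$ acquire in the limit the singular parts $8\pi^2\cH^2|_\Sigma$ and $8\pi^2\Pi\,\cH^2|_\Sigma$.

We finally compute the current. Up to $O(r^2)$, the metric is the orthogonal sum of the fibre metric and the horizontal metric $g_\Sigma-2\ip{\mathrm{II},y}$. So
\[
\star G=\pm(1-\ip{H,y})\,G\wedge\mathrm{vol}_\Sigma+q(G),
\]
where $q$ is a smooth bundle map vanishing to second order on $\Sigma$. The form $G\wedge\mathrm{vol}_\Sigma=F\wedge\mathrm{vol}_\Sigma$ is $d_{A_\lambda}$-closed, by the Bianchi identity. Hence
\[
|j|=|d_{A_\lambda}\star F|=2^{-1/2}|H||G|+O(1/r),
\]
uniformly in $\lambda$. The error has $L^2$ norm $O(\rho)$ on the tube of radius $\rho$. Letting first $\lambda\to0$ and then $\rho\to0$, we obtain
\[
\int_M|j_{A_\lambda}|^2\to\int_M|j_A|^2+4\pi^2\int_\Sigma|H|^2.
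\]
The term $2\ip{P,T}$ contributes a further $16\pi^2\int_\Sigma\tr_\Sigma P$.
\end{proof}

Theorems \ref{lower} and \ref{recovery} together give the precise form of \eqref{key}.

\begin{cor}\label{relax}
In the setting of Theorem \ref{recovery}, the minimum of $\liminf\cS(A_i)$ over all sequences on $V$ converging to $(A,\Sigma,8\pi^2)$ is $\cS(A)+16\pi^2\cW(\Sigma)$.
\end{cor}

\begin{cor}\label{KE}
Let $M$ be K\"ahler-Einstein with $\mathrm{Ric}=\lambda g$ and $\lambda>0$. Let $\Sigma\subset M$ be a smooth compact complex curve, and let $N\geq3$. On each of the infinitely many $SU(N)$-bundles with $c_2$ dual to $\Sigma$,
\[
\inf\cS=\tfrac{16}{5}\pi^2\lambda\operatorname{Area}(\Sigma).
\]
The minimisers are exactly the Hermitian Yang-Mills connections, and they exist on only finitely many of these bundles.
\end{cor}

\begin{proof}
Here $P=\frac{\lambda}{10}g$, so $\cL=|j|^2+\frac{2\lambda}5|F|^2$. Let $\omega$ be the K\"ahler form. Then $\int|F|^2\geq8\pi^2\int c_2\wedge\omega=8\pi^2\operatorname{Area}(\Sigma)$. Equality holds exactly for Hermitian Yang-Mills connections, and these have $j=0$ \cite{Tian}. Since $\Sigma$ is minimal, Theorem \ref{recovery} with $A$ trivial shows that the resulting bound is the infimum. A Hermitian Yang-Mills bundle is slope-semistable. On a polarised projective manifold, such bundles with fixed rank, $c_1$, and $c_2$ form a bounded family \cite{Mar,Langer}. So only finitely many values of $c_3$ occur.
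\end{proof}

\section{The action on the round sphere}

\subsection{The sharp compactness theorem}

\begin{thm}\label{threshold}
Let $A_i$ be connections on $SU(N)$-bundles over $S^6$ with $\cS(A_i)\leq\Lambda<64\pi^3$. Then a subsequence has finite concentration set. In particular, it converges modulo gauge, weakly in $W^{2,2}_{loc}$, away from finitely many points, and $\int|F_i|^2\to\int|F_A|^2$. For $N\geq3$, every $SU(N)$-bundle carries a sequence with $\cS(A_i)\to64\pi^3$ that concentrates on a 2-sphere.
\end{thm}

\begin{proof}
The last statement is Theorem \ref{recovery} for a great 2-sphere and the trivial connection.

For the first, note that $\cS\geq2\int|F|^2$ for \emph{every} unit round metric in the conformal class. In stereographic coordinates, this says that
\[
\int_{\R^6}\frac{4\lambda^2}{(\lambda^2+|x-p|^2)^2}\,|F_i|^2dx\leq\frac\Lambda2\qquad(p\in\R^6,\ \lambda>0).
\]
This family of inequalities is preserved by translations and dilations. So it holds for the limit measure $\mu'$ of any iterated blow-up taken in these coordinates. If $\mu'(B_\rho(0))=\pi\Theta\rho^2$ for all $\rho$, the integral with $p=0$ equals $4\pi\Theta$, and so
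\begin{equation}\label{LiYau}
\Theta\leq\Lambda/8\pi<8\pi^2.
\end{equation}
By Theorem \ref{structure}, the concentration sets of the sequence and of all its iterated blow-ups are therefore $\cH^2$-null.

Suppose that $\Sigma$ contains distinct points $x_m$ converging to $x$. Blow up at $x$ with the radii $d(x_m,x)$. Regularity is an open condition under convergence of points and measures, so the new concentration set contains a unit vector $p$. By \eqref{conical}, $j_i$ and $\iota_{\partial_r}F_i$ tend to zero in $L^2$ near $p$. Now blow up again at $p$. We obtain a sequence on $\R^6$ with $\kappa=0$, for which the origin is not regular. The contractions of its curvatures with the constant field $p$ and with the Euler field both tend to zero in $L^2_{loc}$.

By \eqref{invariant}, its limit measure $\mu'$ is homogeneous of degree 2 and invariant along $\R p$. If its concentration set contained a point off $\R p$, it would contain a half-plane, which is impossible. So the limit connection is smooth and Yang-Mills on $\R^6\setminus\R p$. By the vanishing of the two contractions, it is the pull-back of a Yang-Mills connection $B$ on the unit sphere $S^4\subset p^\perp$. Since $\mu'\neq0$ and $\mu'$ has no singular part, $B$ is not flat.

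The approximating connections are smooth on large balls, so their forms $\tr(F_i\wedge F_i)$ are exact there. These forms converge in $L^1_{loc}$ off the line. Pairing them with a Thom form of $S^4$ shows that $\int_{S^4}\tr(F_B\wedge F_B)=0$. Thus $F_B^+$ and $F_B^-$ have equal, nonzero $L^2$ norms, and (C) gives $\int|F_B|^2\geq16\pi^2$. But
\[
\mu'(B_\rho(0))=\frac{\pi\rho^2}{2}\int_{S^4}|F_B|^2\geq\pi\cdot8\pi^2\cdot\rho^2,
\]
which contradicts \eqref{LiYau}. Hence $\Sigma$ is finite.
\end{proof}

\subsection{The infimum on each bundle}

For $N\geq3$, let $V_k$ be the $SU(N)$-bundle over $S^6$ with $\int\ch_3=k$. These are all the $SU(N)$-bundles over $S^6$. Let $E_k$ be the infimum of $\cS$ on $V_k$. We already know that $E_k\leq64\pi^3$.

\begin{thm}\label{infimum}
Let $N\geq4$. There is a constant $c>0$ such that $c\leq E_k<64\pi^3$ for all $k\neq0$.
\end{thm}

\begin{proof}
If $\cS(A)$ is small, Lemmas \ref{mono} and \ref{epsreg} give $\int|F|^3\leq C\cS(A)^{3/2}$. Then $k=0$ by Chern-Weil theory. This proves the lower bound.

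For the upper bound, it suffices to take $N=4$ and $k\geq1$, and to find a Yang-Mills connection with $\int|F|^2<32\pi^3$ on $V_k$ or $V_{-k}$. A reflection interchanges these two bundles. We use a reduction to ordinary differential equations, as in \cite{Gastel}, and give the argument because we need the energy bound.

Write the round metric as $dt^2+\cos^2t\,d\phi^2+\sin^2t\,g_{S^4}$, with $0<t<\pi/2$. Let $\nd$ be the Levi-Civita connection on the spinor bundle of $S^4$. Let $\gamma$ be Clifford multiplication, regarded as a skew-Hermitian 1-form, and let $\Gamma$ be the chirality operator. The connection $\nd+\frac12\gamma$ is flat. For real functions $w(t)$ and $h(t)$, put
\[
A=\nd+\frac w2\gamma+\frac i2(h\Gamma+k)\,d\phi.
\]
Its curvature is trace-free, and $\int|F|^2=\frac{16}{3}\pi^3I(w,h)$, where
\[
I=\int_0^{\pi/2}\Big(\frac{4w'^2}{\sin^2t}+\frac{h'^2}{\cos^2t}+\frac{4h^2w^2}{\sin^2t\cos^2t}+\frac{6(1-w^2)^2}{\sin^4t}\Big)\sin^4t\cos t\,dt.
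\]
By direct computation, $\delta_AF=0$ reduces to the Euler-Lagrange equations of $I$, namely
\begin{align}
(w'\sin^2t\cos t)'&=\frac{\sin^2t}{\cos t}h^2w-3(1-w^2)w\cos t,\label{odew}\\
\Big(\frac{\sin^4t}{\cos t}h'\Big)'&=4\frac{\sin^2t}{\cos t}w^2h.\label{odeh}
\end{align}

Minimise $I$ subject only to $h(\pi/2)=k$. By truncation we may assume that $0\leq w\leq1$ and $0\leq h\leq k$, and the direct method gives a minimiser. We have $I(0,k)=6$. For $w$ supported near $t=0$, the quadratic part of $I(w,k)$ is $\int(4t^2w'^2-12w^2)\,dt$ to leading order. This takes negative values, since the best constant in Hardy's inequality is $1/4$. So the minimiser has $I<6$, which is the required bound. In particular $w\not\equiv0$, and then $w>0$ by \eqref{odew}.

We must show that $A$ extends over both ends. Near $t=0$, let a dot denote $t\,d/dt$. The equations become
\[
\ddot w+\dot w+3w(1-w^2)=O(t^2)(|w|+|\dot w|),\quad\ddot h+3\dot h-4w^2h=O(t^2)(|h|+|\dot h|).
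\]
Since $w$ and $h$ are bounded, so are their dotted derivatives. The bounded function $\frac12\dot w^2-\frac34(1-w^2)^2$ has dotted derivative $-\dot w^2+O(t^2)$. Hence $\dot w\to0$, and $w$ tends to 0 or 1. The limit 0 is excluded, because $\ddot w+\dot w+3w=0$ is oscillatory and $w>0$. At $(w,h)=(1,0)$, the characteristic exponents are $2,-3$ for $1-w$ and $1,-4$ for $h$. Therefore, for every $\eps>0$,
\[
|1-w|+|\dot w|=O(t^{2-\eps}),\qquad|h|+|\dot h|=O(t^{1-\eps}).
\]
So in a parallel frame for $\nd+\frac12\gamma$, the connection is of class $W^{1,p}$ across $t=0$, for all $p<\infty$.

At the other end, put $s=\pi/2-t$. The right-hand side of \eqref{odeh} is integrable there because $I<\infty$, so $h'=O(s)$. The exponents of \eqref{odew} are $\pm k$, so $|w|+s|w'|=O(s^{k-\eps})$. After the gauge transformation that removes $\frac{ik}2(\Gamma+1)d\phi$, the connection is again of class $W^{1,p}$ for all $p<\infty$. Both ends have codimension at least 2, so $A$ is a weak Yang-Mills connection on a bundle over $S^6$. It is smooth by (B). Its determinant is flat, so it is an $SU(4)$-connection.

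To identify the bundle, deform the profiles so that $w$ is supported in $t<\pi/4$ and $h$ in $t>\pi/4$. On the first region, $\ch_3(F)=0$. On the second, $A$ is the sum of the two half-spinor connections of $S^4$, tensored with line bundles over a disc whose first Chern forms have integrals $\pm k/2$. The half-spinor bundles have $\int\ch_2=\pm1$, so $|\int\ch_3|=k$.
\end{proof}

\section{Existence of minimisers}

\subsection{Statement of the theorem}

Let $Z\subset S^6$ be finite. A metric in the round conformal class on $S^6\setminus Z$ has \emph{cylindrical ends} if, near each point of $Z$, it equals $|x|^{-2}dx^2$ in some stereographic chart centred at that point. Let $A$ be a connection on $S^6\setminus Z$ with $\int_{B_\rho}|F|^2=O(\rho^2)$ at each puncture, in the round metric. Define
\[
\cS_Z(A)=\int_{S^6\setminus Z}\cL\,dv,
\]
computed in a metric with cylindrical ends. By \eqref{three}, the integrand is nonnegative on the ends. Two such metrics differ by a conformal factor that is smooth on $S^6$. So, by \eqref{conf} and a cutoff argument, $\cS_Z$ does not depend on the choice. In the same way, $\cS_Z(A)=\cS(A)$ if $A$ is smooth on $S^6$.

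\begin{thm}\label{exist}
Let $N\geq4$ and $k\in\Z$, and let $A_i$ be any minimising sequence for $\cS$ on $V_k$. After passing to a subsequence, there are M\"obius transformations $\varphi_i^a$, finite sets $Z^a$, and smooth solutions $A^a$ of $\mathfrak{D}A=0$ on $S^6\setminus Z^a$, for $a=1,\dots,m$, with the following properties. Modulo gauge, $(\varphi_i^a)^*A_i\to A^a$ strongly in $W^{2,2}_{loc}(S^6\setminus Z^a)$, and
\[
E_k=\sum_{a=1}^m\cS_{Z^a}(A^a).
\]
The $A^a$ are the vertices of a tree, whose edges are long cylinders on which the action of $A_i$ tends to zero.
\end{thm}

For the rest of this section, fix $\Lambda$ with $E_k<\Lambda<64\pi^3$. This is possible by Theorem \ref{infimum}.

\subsection{Regular points}

\begin{prop}\label{strong}
Near a regular point of a minimising sequence, the $A_i$ converge in Coulomb gauge strongly in $W^{2,2}_{loc}$. The limit is a smooth solution of $\mathfrak{D}A=0$.
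\end{prop}

\begin{proof}
We work in the round metric, on a ball where the scale-invariant $W^{1,3}$ norms of the $A_i$ are at most a small constant $\eps$. Let $a$ range over a bounded set of $W^{2,2}$ forms with fixed compact support in the ball. Then $\cS(A_i+ta)$ is a polynomial in $t$ with bounded coefficients, and it is at least $\cS(A_i)-o(1)$. So its linear coefficient tends to zero, uniformly in $a$. That is,
\begin{equation}\label{PS}
\int\big(\ip{j_i,L_ia}+2\ip{F_i,d_{A_i}a}\big)\to0,
\end{equation}
where the linearisation of the current has the form
\[
L_ia=\delta da+A_i*\partial a+(\partial A_i+A_i*A_i)*a.
\]
For fixed smooth $a$, the forms $L_ia$ converge strongly in $L^2$. Hence the limit $A$ is a weak critical point.

Let $v_i=A_i-A$, let $\chi$ be a cutoff, and put $n_i=\|\chi v_i\|_{W^{2,2}}$. By \eqref{coulomb} and the Sobolev inequality,
\begin{equation}\label{diff}
\|\chi(j_i-j_A)-\Delta(\chi v_i)\|_{L^2}\leq C\eps n_i+o(1).
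\end{equation}
Since $\delta v_i=0$, the same bound holds for $L_i(\chi v_i)-\Delta(\chi v_i)$. Also $L_i(\chi^2v_i)-\chi L_i(\chi v_i)\to0$ strongly in $L^2$, and $L_i(\chi^2v_i)\to0$ weakly. So \eqref{PS} with $a=\chi^2v_i$ gives $\|\Delta(\chi v_i)\|_{L^2}^2\leq C\eps n_i^2+o(1)$. Thus $n_i\to0$.

For regularity, write $j=j_A$, and combine the weak equation with the identity $\delta_Aj=0$. In the sense of distributions,
\[
\Delta j=\partial(A*j)+U*j+f,\qquad U\in L^3,\quad f\in L^2.
\]
On a small ball, $\|A\|_{L^6}$ and $\|U\|_{L^3}$ are small. The operator $w\mapsto\Delta^{-1}(\partial(A*w)+U*w)$ is then a contraction on both $L^2$ and $L^3$. In the equation for $\chi j$, the remaining terms lie in $\partial L^2+L^{3/2}$, which $\Delta^{-1}$ maps into $L^3$. Hence $j\in L^3_{loc}$. Now read \eqref{coulomb} as $\Delta A=j+U'*A$ with $U'\in L^3$. The same argument gives $A\in L^{12}_{loc}$, and so $A\in W^{2,12/5}_{loc}$. The coefficients of both equations are now subcritical, and elliptic bootstrapping shows that $A$ is smooth.
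\end{proof}

\subsection{Necks}

We now regard $S^6$ with two points removed as $\R\times S^5$. By the \emph{action on an interval} $I$ we mean the integral over $I\times S^5$ of the nonnegative density in \eqref{three}.

\begin{lem}\label{window}
Let $A_i$ be connections on $S^6$ with $\cS(A_i)\leq\Lambda$, whose action on an open interval $I$ tends to zero. On each compact subcylinder of $I\times S^5$, a subsequence converges in a global gauge, strongly in $W^{2,2}$, to the pull-back of a smooth Yang-Mills connection on $S^5$.
\end{lem}

\begin{proof}
On $I\times S^5$ we have $\kappa=0$, and $\mu$ is translation invariant by \eqref{invariant}. By Theorem \ref{threshold}, $\mu$ has positive density at only finitely many points, and hence at none. So all points are regular. The limit is Yang-Mills and satisfies $\iota_{\partial_t}F=0$. By \eqref{diff}, the convergence is strong in local Coulomb gauges.

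To patch these, we use an observation of Rivi\`ere \cite{Riv}. A transition function between Coulomb gauges $A_i$ and $A_i'$ satisfies
\[
du_i=u_iA_i'-A_iu_i,\qquad\Delta u_i=du_i*A_i+du_i*A_i'.
\]
Since $W^{2,2}$ embeds in the Lorentz space $L^{6,2}$, the functions $\Delta u_i$ converge locally in $L^{3,1}$. So the $u_i$ converge locally uniformly, as well as in $W^{3,2}_{loc}$. The patching argument of \cite[Section 4.4.2]{DK} then applies.
\end{proof}

\begin{prop}\label{neck}
There is an $\eta>0$, depending only on $\Lambda$ and $N$, with the following property. Let $A_i$ be a minimising sequence on $V_k$ whose action on $[a_i,b_i]$ is at most $\eta$. If $a_i'-a_i\to\infty$ and $b_i-b_i'\to\infty$, then its action on $[a_i',b_i']$ tends to zero.
\end{prop}

\begin{proof}
We will replace the neck by a slowly traversed path of Yang-Mills connections on $S^5$. This must be done without changing the bundle.

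Every $SU(N)$-bundle over $S^5$ is trivial. Let $\cs$ be the Chern-Simons functional of $\ch_3$. It is real-valued in a trivialisation, and it is gauge invariant modulo $\Z$. Let $\cY$ be the set of pairs $([B],\beta)$, where $B$ is a Yang-Mills connection on $S^5$ and $\beta\in\cs(B)+\Z$. Call two pairs \emph{joinable} if their connections are linked by a smooth path of Yang-Mills connections, along which $\cs$ changes by the difference of the two numbers $\beta$. This is an equivalence relation.

Its classes are open. Indeed, the Yang-Mills connections near $B$ in a Coulomb slice form a finite-dimensional real analytic set \cite{Koiso}. By stratification and curve selection \cite{Loj}, each point of this set near $B$ is joined to $B$ by a piecewise smooth path within the set. Such a path can be reparametrised smoothly.

On pairs consisting of a connection on $Q=[0,1]\times S^5$ and a real number, define the pseudometric
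\[
d\big((A,\beta),(A',\beta')\big)=\inf_u\|u^*A-A'\|_{L^2(Q)}+|\beta-\beta'|.
\]
It applies to $\cY$ by pull-back, and it separates the points of $\cY$. By Lemma \ref{window}, there is a $K$ such that $\|F\|_{L^3(Q)}\leq K$ whenever $\cS\leq\Lambda$ and the action on $[-1,3]$ is small enough. By (B), the set $\cY_K\subset\cY$ on which $\|F_B\|_{L^3}\leq K$ is compact modulo integer shifts of $\beta$. So there is a $\delta>0$ such that points of $\cY_K$ at distance at most $2\delta$ are joinable.

Trivialise $V_k$ over the cylinder, and let $P_i(s)$ be the pair formed by $A_i|_{[s,s+1]\times S^5}$ and $\cs(A_i|_{t=s})$. If $\eta$ is small enough and $[t-1,t+3]\subset[a_i,b_i]$, then a single point of $\cY_K$ lies within $\delta$ of $P_i(s)$ for all $s\in[t,t+1]$. This follows from Lemma \ref{window}, arguing by contradiction. Moving along the neck in unit steps, we conclude that, for fixed $i$, all points of $\cY_K$ within $\delta$ of some $P_i(s)$, $a_i+1\leq s\leq b_i-3$, are joinable.

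We may enlarge $[a_i',b_i']$ so that the action within distance 4 of its endpoints tends to zero. By Lemma \ref{window}, near these endpoints the $A_i$ converge strongly to Yang-Mills connections $B_-$ and $B_+$. By the previous paragraph, for large $i$ there is a path $B_i(s)$, $0\leq s\leq1$, of Yang-Mills connections from $[B_-]$ to $[B_+]$, constant near its ends, along which $\cs$ changes by
\[
\int_{[a_i',b_i']\times S^5}\ch_3(F_i)+o(1).
\]
The connection $B_i(t/L)$ on $[0,L]\times S^5$ has $|j|+|\iota_{\partial_t}F|\leq C_i/L$. Choose $L=L_i$ so large that its action tends to zero.

Now remove $[a_i',b_i']\times S^5$ and insert this cylinder, interpolating at both ends with a cutoff. By strong convergence, the interpolation changes the action and $\int\ch_3$ by $o(1)$. The resulting manifold is again conformally $S^6$. The integer $\int\ch_3$ has changed by $o(1)$, so for large $i$ the bundle is still $V_k$. The action has decreased by the action on $[a_i',b_i']$, up to $o(1)$. Since $A_i$ is minimising, the proposition follows.
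\end{proof}

\subsection{Proof of Theorem \ref{exist}}

By Theorem \ref{threshold} and Proposition \ref{strong}, a minimising sequence converges strongly to a smooth solution $A$ away from a finite set $Z$.

In a stereographic chart, let $\ell_{i,y}$ be the measure $\cL\,dv$ of $A_i$ for the cylindrical metric $|x-y|^{-2}dx^2$. It is nonnegative and has total mass $\cS(A_i)$. For a point $p$ of the chart, put
\[
q(p)=\lim_{\rho\to0}\lim_{i\to\infty}\ell_{i,p}(B_\rho(p)).
\]
Test \eqref{conf} with a cutoff equal to 1 near $p$. This shows that $q(p)$ is independent of the chart, and that it is unchanged if we replace $\ell_{i,p}$ by $\ell_{i,y_i}$ with $y_i\to p$. By strong convergence, it also shows that $q(p)=0$ for $p\notin Z$. Computing $\cS(A_i)$ in a metric with cylindrical ends at $Z$, we find that
\begin{equation}\label{split}
E_k=\cS_Z(A)+\sum_{p\in Z}q(p).
\end{equation}
It therefore suffices to show that each $q=q(p)$ is the total action of a finite, possibly empty, tree of rescaled limits. We do this for all minimising sequences at once, by induction on $\lfloor2q/\eta\rfloor$.

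Suppose that $q<\eta$. Then, for some $\rho$ and all large $i$, the action on the half-cylinder $B_\rho(p)\setminus\{p\}$ is at most $\eta$. For each $i$, the action on a sufficiently distant tail is arbitrarily small. So Proposition \ref{neck} gives $q=0$.

Now suppose that $q\geq\eta$. Choose $\rho$ so that $\bar B_\rho(p)\cap Z=\{p\}$ and $\lim\ell_{i,p}(B_\rho(p))<q+\eta/4$. Let $\lambda_i>0$ be the least radius for which some $y_i\in\bar B_{\rho/2}(p)$ satisfies
\[
\ell_{i,y_i}(B_{\lambda_i}(y_i))\geq q-\eta/2.
\]
Then $\lambda_i\to0$ by the definition of $q$. Also $y_i\to p$, since the function $q$ vanishes at the other points of the ball. The action on the annulus $\lambda_i<|x-y_i|<\rho/2$ is at most $\eta$ for large $i$. By Proposition \ref{neck},
\begin{equation}\label{noneck}
\lim_{R\to\infty}\limsup_{i\to\infty}\ell_{i,y_i}\big(\{R\lambda_i<|x-y_i|<1/R\}\big)=0.
\end{equation}

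Pull the sequence back by $x\mapsto y_i+\lambda_ix$. The result is again minimising. Let $A'$, $Z'$, and $q'$ be its data, where we include $\infty$ in $Z'$. Since $\ell_{i,y_i}$ has total mass $E_k+o(1)$, equation \eqref{noneck} says that $q+q'(\infty)=E_k$. Comparing this with \eqref{split} for the new sequence, we obtain
\[
q=\cS_{Z'}(A')+\sum_{p'\in Z'\setminus\{\infty\}}q'(p').
\]
Each $q'(p')$ in this sum is at most $q-\eta/2$. Otherwise the ball of radius $\lambda_i/2$ about $y_i+\lambda_ip'$ would contradict the minimality of $\lambda_i$. So the induction hypothesis applies to each of these finitely many terms. The proof of Theorem \ref{exist} is complete. \qed

\subsection{A comment on the punctures and on the numbers $E_k$}\label{comment}

By \eqref{three}, the cylinder over any Yang-Mills connection on $S^5$ is a solution with zero action. So finite action does not make a point singularity removable, in contrast with (C). We have not determined whether such singularities actually occur in Theorem \ref{exist}.

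Nor have we computed $E_k$. For $k=1$, the functions $w=\cos t$ and $h=\sin t$ solve \eqref{odew} and \eqref{odeh}. They give the Levi-Civita connection on a half-spinor bundle of $S^6$, which has $|F|^2=15$. Thus $E_{\pm1}\leq32\pi^3$ for $N\geq4$. It is natural to ask whether equality holds, and whether $E_k\to64\pi^3$ as $|k|\to\infty$.

\begin{thebibliography}{99}

\bibitem{ADHM} M.F. Atiyah, V.G. Drinfeld, N.J. Hitchin, and Yu.I. Manin, \emph{Construction of instantons}, Phys. Lett. A \textbf{65} (1978), 185--187.

\bibitem{BP} G. Bellettini and M. Paolini, \emph{Approssimazione variazionale di funzionali con curvatura}, Seminario di Analisi Matematica, Univ. Bologna, 1993.

\bibitem{BGKW} S. Blitz, A.R. Gover, J. Kopi\'nski, and A. Waldron, \emph{Einstein and Yang-Mills implies conformal Yang-Mills}, arXiv:2601.09975.

\bibitem{Brendle} S. Brendle, \emph{On the construction of solutions to the Yang-Mills equations in higher dimensions}, arXiv:math/0302093.

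\bibitem{DK} S.K. Donaldson and P.B. Kronheimer, \emph{The Geometry of Four-Manifolds}, Oxford University Press, 1990.

\bibitem{Fef} C. Fefferman, \emph{The uncertainty principle}, Bull. Amer. Math. Soc. \textbf{9} (1983), 129--206.

\bibitem{Gastel} A. Gastel, \emph{Yang-Mills connections of cohomogeneity one on $SO(n)$-bundles over Euclidean spheres}, Asian J. Math. \textbf{17} (2013); arXiv:1107.5952.

\bibitem{GS} A. Gastel and C. Scheven, \emph{Minimizers of higher order gauge invariant functionals}, arXiv:1501.02089.

\bibitem{GLWZ} A.R. Gover, E. Latini, A. Waldron, and Y. Zhang, \emph{Conformally compact and higher conformal Yang-Mills equations}, arXiv:2311.11458.

\bibitem{GPS} A.R. Gover, L.J. Peterson, and C. Sleigh, \emph{A conformally invariant Yang-Mills type energy and equation on 6-manifolds}, arXiv:2107.08515.

\bibitem{GW} C.R. Graham and E. Witten, \emph{Conformal anomaly of submanifold observables in AdS/CFT correspondence}, Nuclear Phys. B \textbf{546} (1999), 52--64.

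\bibitem{GKS} M. Gursky, C.L. Kelleher, and J. Streets, \emph{A conformally invariant gap theorem in Yang-Mills theory}, Comm. Math. Phys. \textbf{361} (2018), 1155--1167.

\bibitem{HLW} X. Han, J. Li, and Y. Wen, \emph{Nonclosure of stationary Yang-Mills connections under weak convergence}, arXiv:2609.23338.

\bibitem{Jiang} W. Jiang, \emph{Critical connections and stability in higher conformal Yang-Mills theory}, arXiv:2608.15628.

\bibitem{Koiso} N. Koiso, \emph{Yang-Mills connections and moduli space}, Osaka J. Math. \textbf{24} (1987), 147--171.

\bibitem{Langer} A. Langer, \emph{Semistable sheaves in positive characteristic}, Ann. of Math. \textbf{159} (2004), 251--276.

\bibitem{LY} P. Li and S.-T. Yau, \emph{A new conformal invariant and its applications to the Willmore conjecture and the first eigenvalue of compact surfaces}, Invent. Math. \textbf{69} (1982), 269--291.

\bibitem{Lin} F.-H. Lin, \emph{Gradient estimates and blow-up analysis for stationary harmonic maps}, Ann. of Math. \textbf{149} (1999), 785--829.

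\bibitem{Loj} S. {\L}ojasiewicz, \emph{Ensembles semi-analytiques}, IHES notes, 1965.

\bibitem{Mar} M. Maruyama, \emph{On boundedness of families of torsion free sheaves}, J. Math. Kyoto Univ. \textbf{21} (1981), 673--701.

\bibitem{Moser} R. Moser, \emph{Energy concentration for almost harmonic maps and the Willmore functional}, Math. Z. \textbf{251} (2005), 293--311.

\bibitem{NV} A. Naber and D. Valtorta, \emph{Energy identity for stationary Yang Mills}, Invent. Math. \textbf{216} (2019), 847--925.

\bibitem{Preiss} D. Preiss, \emph{Geometry of measures in $\R^n$: distribution, rectifiability, and densities}, Ann. of Math. \textbf{125} (1987), 537--643.

\bibitem{Price} P. Price, \emph{A monotonicity formula for Yang-Mills fields}, Manuscripta Math. \textbf{43} (1983), 131--166.

\bibitem{Riv} T. Rivi\`ere, \emph{Interpolation spaces and energy quantization for Yang-Mills fields}, Comm. Anal. Geom. \textbf{10} (2002), 683--708.

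\bibitem{RS} M. R\"oger and R. Sch\"atzle, \emph{On a modified conjecture of De Giorgi}, Math. Z. \textbf{254} (2006), 675--714.

\bibitem{Sed} S. Sedlacek, \emph{A direct method for minimizing the Yang-Mills functional over 4-manifolds}, Comm. Math. Phys. \textbf{86} (1982), 515--527.

\bibitem{Simon} L. Simon, \emph{Existence of surfaces minimizing the Willmore functional}, Comm. Anal. Geom. \textbf{1} (1993), 281--326.

\bibitem{Tian} G. Tian, \emph{Gauge theory and calibrated geometry, I}, Ann. of Math. \textbf{151} (2000), 193--268.

\bibitem{U1} K. Uhlenbeck, \emph{Removable singularities in Yang-Mills fields}, Comm. Math. Phys. \textbf{83} (1982), 11--29.

\bibitem{U2} K. Uhlenbeck, \emph{Connections with $L^p$ bounds on curvature}, Comm. Math. Phys. \textbf{83} (1982), 31--42.

\bibitem{Weh} K. Wehrheim, \emph{Uhlenbeck Compactness}, European Mathematical Society, 2004.

\end{thebibliography}

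\end{document}
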